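\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,times}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newenvironment{appproof}[1]{\noindent\textbf{Proof of #1:}}{$\blacksquare$\vskip\belowdisplayskip}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\grec}{g_{\mathrm{rec}}}
\newcommand{\gst}{g_{\mathrm{st}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ev}{\mathcal{E}}
\newcommand{\disc}{\mathcal{D}}
\newcommand{\hW}{\widehat W}
\newcommand{\hP}{\widehat P}
\newcommand{\hX}{\widehat X}
\newcommand{\om}{\hat\omega}
\newcommand{\sg}{\mathsf{s}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\MI}{\mathrm{MI}}
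\newcommand{\diag}{\mathrm{diag}}
\newcommand{\var}{\mathrm{Var}}

\title{Sequence-Length Requirement of Distance-Based Phylogeny Reconstruction:
Reaching the Reconstruction Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a distance-based method recovers a phylogeny on $n$ species from sequences of length $O(\log n)$ throughout the phase in which ancestral states can be reconstructed. This holds for every general time-reversible model with discretized branch lengths, and the range is optimal. Previous results for general models stopped at the Kesten-Stigum bound.

We also remove the discretization. Logarithmic length suffices for every model in the Kesten-Stigum zone, and up to the optimal threshold for all equal-input models, all group-based models and almost every reversible rate matrix.

One step of the proof shows that, for sequences of length up to order $\sqrt n$, pairwise comparisons determine the whole alignment up to the order of the sites, with high probability.
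\end{abstract}

\section{Introduction}

A \emph{phylogeny} is a tree recording how present-day species descend from their common ancestors~\cite{Fel04}. It is usually inferred from an alignment, which provides a molecular sequence of length $k$ for each of $n$ species. \emph{Distance-matrix methods} look at these sequences only two at a time. \emph{Holistic methods}, such as maximum likelihood, use the full pattern of states at each site.

We study how fast $k$ must grow with $n$ for the tree to be recovered with high probability. Counting trees shows that $k=\Omega(\log n)$ is necessary~\cite{ESSW99}. For which branch lengths is this rate attained? And is the range smaller for distance methods?

\paragraph{Context.}
With bounded branch lengths, polynomial $k$ always suffices~\cite{ESSW99}. Steel~\cite{Ste01} conjectured that logarithmic $k$ suffices when the root state of a deep tree can be estimated from its leaves. For the two-state symmetric model this was proved by Mossel~\cite{Mos04} on balanced trees, and by Daskalakis, Mossel and Roch~\cite{DMR11} on general trees with discretized branch lengths.

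Roch~\cite{Roch09} showed that distance methods also benefit from this phenomenon. For every general time-reversible (GTR) model he obtained $k=\mathrm{poly}(\log n)$, and later $k=O(\log n)$~\cite{Roch11}. Both results assume that branch lengths are discretized and lie in the \emph{Kesten-Stigum zone}, where linear estimators of the root state succeed. Without discretization, logarithmic length is known in this zone under a molecular clock~\cite{Roch11}, and Mossel, Roch and Sly~\cite{MRS13} obtained $k=O(\log^2 n)$ on balanced trees. (The two-state result of~\cite{MHR13} is stated without discretization, but see the discussion in~\cite{RS17}.)

\paragraph{Beyond the Kesten-Stigum zone.}
For many models the root can be estimated well outside this zone. Examples are strongly asymmetric two-state models~\cite{Mos01} and symmetric models with at least five states~\cite{Sly11}. Mossel, Roch and Sly~\cite{MRS11} proved that polynomial length is necessary once root estimation fails. They also gave a holistic method with $k=O(\log n)$ in part of the intermediate range, for symmetric models with very many states. They asked where the threshold for phylogeny reconstruction lies, and Roch~\cite{Roch09} asked whether distance methods achieve $k=O(\log n)$ in the reconstruction phase.

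We answer both questions for every GTR model in the discretized setting of~\cite{Roch09,Roch11}: the threshold is that of root estimation, and distance methods reach it. For arbitrary branch lengths we obtain the same answer outside a null set of rate matrices.

\paragraph{Further related work.}
The sequence-length requirement of maximum likelihood is analyzed in~\cite{RS17}. Root estimation with bounded messages is studied in~\cite{JKLM19}, and by comparison of channels in~\cite{GRP20}, in both cases for the two-state symmetric model. Recent preprints~\cite{OAI26} report that the Kesten-Stigum bound is tight for the three- and four-state symmetric models. We do not use these results.

\subsection{Definitions}

\paragraph{Phylogenies.} Our setting is that of~\cite{Roch09}.
\begin{definition}[Phylogeny]
A \emph{phylogeny} is a rooted binary tree with root $\rho$, leaf set $[n]$ and branch lengths $\tau_e>0$. We write $\tau(u,v)$ for the length of the path from $u$ to $v$. The set of phylogenies with all lengths in $[f,g]$ is $\Y^{f,g}$. The subset in which all lengths are multiples of $\Delta$ is $\Y^{f,g}_\Delta$.
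\end{definition}

\paragraph{Model of molecular sequence evolution.}
Let $\Phi$ be a set of $\varphi\ge2$ states.
\begin{definition}[GTR Model]
A \emph{rate matrix} $Q$ on $\Phi$ has positive off-diagonal entries and zero row sums, and is reversible for a distribution $\pi$. We write $M_t=e^{tQ}$. The root receives a state $\xi_\rho\sim\pi$, which evolves along each edge $e$ according to $M_{\tau_e}$. The $k$ sites are independent copies $(\xi^i_v)_v$ of this process. Unless stated otherwise, $Q$ is normalized so that its second largest eigenvalue is $-1$.
\end{definition}
Let $\Pi$ be the matrix all of whose rows equal $\pi$.
\begin{example}[Equal-Input and Group-Based Models]
We call $Q$ \emph{equal-input} if $Q=\Pi-I$. This covers all two-state models and the symmetric (Potts) models. We call $Q$ \emph{group-based} if $\Phi$ is an abelian group and $Q_{xy}$ depends only on $y-x$. This covers the Jukes-Cantor and Kimura models.
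\end{example}

\paragraph{Phylogenetic reconstruction.}
Let $T$ be the unrooted tree obtained by merging the two edges at $\rho$.
\begin{definition}[Phylogenetic Reconstruction Problem]
An algorithm \emph{solves the reconstruction problem} on a class of phylogenies with sequence length $k(n)$ if, from $k(n)$ sites at the leaves, it outputs the topology of $T$ with probability tending to $1$, uniformly over the class. It may depend on $Q,f,g,\Delta$. It must run in time polynomial in $n$ and $k$, with real arithmetic at unit cost.
\end{definition}
\begin{definition}[Distance Method]\label{def:distance}
An algorithm is \emph{distance-based} if it sees the data only through the correlation matrices
\[
\widehat F^{ab}_{xy}=\frac1k\,\big|\{i:\xi^i_a=x,\ \xi^i_b=y\}\big|,\qquad a,b\in[n],\quad x,y\in\Phi.
\]
\end{definition}
The Kesten-Stigum bound is $g^*=\ln\sqrt2$. The strongest earlier result for general $Q$ and general trees is the following.
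\begin{theorem}[Kesten-Stigum Zone~\cite{Roch11}]\label{thm:roch}
For every $Q$ and $0<\Delta\le f\le g<g^*$, a distance-based method solves the reconstruction problem on $\Y^{f,g}_\Delta$ with $k=O(\log n)$.
\end{theorem}

\paragraph{Thresholds.}
For general $Q$, root estimation is not known to be monotone in the branch lengths~\cite{MRS11}. We therefore define its threshold by the worst case.
\begin{definition}[Reconstruction Thresholds]
Let $Q$ be a rate matrix, not necessarily normalized. The \emph{reconstruction threshold} $\grec(Q)$ is the supremum of those $g$ for which
\[
\E\big\|\prob[\xi_\rho=\cdot\mid\xi_{[n]}]-\pi\big\|_1
\]
is bounded away from $0$ over all phylogenies with branch lengths at most $g$. With $Q_\eps=Q+\eps(\Pi-I)$, the \emph{stable threshold} is $\gst(Q)=\lim_{\eps\downarrow0}\grec(Q_\eps)$.
\end{definition}

\subsection{Results}

\begin{theorem}[Main Result]\label{thm:main}
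Let $Q$ be any rate matrix.
\begin{enumerate}
\item $\mathrm{[Discretized\ Lengths]}$ If $0<\Delta\le f\le g<\grec(Q)$, a distance-based method solves the reconstruction problem on $\Y^{f,g}_\Delta$ with $k=\lceil\kappa\Delta^{-2}\log n\rceil$, where $\kappa=\kappa(Q,g)$.
\item $\mathrm{[Arbitrary\ Lengths]}$ If $0<f\le g<\gst(Q)$, a distance-based method solves it on $\Y^{f,g}$ with $k=O(\log n)$. If $g<g^*$, or if $Q$ is equal-input or group-based, one can take $k=\lceil\kappa f^{-2}\log n\rceil$ with $\kappa=\kappa(Q,g)$.
\item $\mathrm{[Lower\ Bound]}$ If $g>\grec(Q)$, there are $\Delta,\alpha>0$ such that no method, distance-based or not, solves it on $\Y^{\Delta,g}_\Delta$ with $k\le n^\alpha$.
\end{enumerate}
\end{theorem}
Part 3 adapts the lower bound of~\cite{MRS11} to our definition of the threshold. Parts 1 and 2 are the new results. The next theorem locates the range in part 2.
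\begin{theorem}[Comparison of Thresholds]\label{thm:thresholds}
For every $Q$ we have $g^*\le\gst(Q)\le\grec(Q)$. If $Q$ is equal-input or group-based, then $\gst(Q)=\grec(Q)$, and this is the usual threshold for the complete binary tree with equal branch lengths. For every $Q$, we have $\gst(Q_\eps)=\grec(Q_\eps)$ for all but countably many $\eps\ge0$. Hence $\gst=\grec$ for Lebesgue-almost every rate matrix.
\end{theorem}
So each of parts 1 and 2 contains Theorem~\ref{thm:roch}. For symmetric models with $\varphi\ge5$ states, both reach strictly beyond $g^*$, by~\cite{Sly11}. The restriction to distance methods costs nothing because of the following fact.
\begin{theorem}[Sequences from Distances]\label{thm:suff}
Let all branch lengths be at least $f>0$, let $p=\min_{x,y}M_f(x,y)$ and let $k\le p\sqrt{n/2}$. With probability at least $1-e^{-p^2n/8}$, the sequences at the leaves can be computed from the correlation matrices in polynomial time, up to a common permutation of the sites.
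\end{theorem}
This is consistent with the observation in~\cite{Roch11} that the distance matrix is not a sufficient statistic in general, since here $k$ is small compared with $n$.

Our results have three limitations. We do not know whether some $Q$ has $\gst(Q)<\grec(Q)$; for such a matrix, the case of arbitrary lengths with $g$ between the two thresholds remains open. We do not treat $g=\grec(Q)$. Finally, the method is not practical: its constants come from compactness arguments, its running time is a polynomial of high degree, and it uses the exact entries of the correlation matrices.

\subsection{Proof Overview}

By Theorem~\ref{thm:suff}, it is enough to design a holistic method. As in~\cite{Mos04,DMR11,MHR13}, we alternate between joining subtrees and summarizing what each subtree knows about its root. We call this summary a \emph{message}. It is a sequence of length $k$ over a fixed finite alphabet.

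\paragraph{Ancestral estimation.}
We first show that, after merging some states, any nonvanishing information about the root has full rank. Messages can then be compared through a determinant. With discretized lengths, the message is a rounded posterior. With arbitrary lengths, we compress each message so as to keep the most empirical information about its sibling. This makes a small error at every level. Below $\gst$ these errors do not accumulate, because each is dominated by a little extra mutation on one edge.

\paragraph{Reusing the data.}
Messages and subtrees are chosen using the same sites on which they are later tested. Earlier work avoids this dependence by recovering parameters exactly~\cite{DMR11,Roch11} or by taking fresh sites at each level~\cite{MRS13}. We instead use a dynamic program in which two subtrees compete only if they occupy the same position in the true tree. Each entry of its table then depends only on the leaves behind that position, and symmetrically on the sites. This is enough for concentration. No join ever has to be undone.

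\subsection{Organization}
Section~\ref{sec:anc} treats ancestral estimation. Section~\ref{sec:trees} describes the algorithm for general trees, and Section~\ref{sec:suff} makes it distance-based. The proofs are in Appendix~\ref{sec:proofs}.

\section{Ancestral Reconstruction and Message Compression}\label{sec:anc}

\subsection{Channels}

A \emph{channel} $W$ is a Markov kernel from $\Phi$ to an output space. For an input $\xi\sim\pi$ with output $s$, the \emph{posterior} is the row vector $X=\prob[\xi=\cdot\mid s]$. We identify channels with the same law of $X$. Every law on the simplex with mean $\pi$ arises in this way. Channels thus form a compact space for the Wasserstein distance $d$ with cost $\|\cdot\|_1$.

Write $W\succeq W'$ if $W'=WK$ for some Markov kernel $K$. By Blackwell's theorem~\cite{Bla53}, this holds if and only if $\E\psi(X)\ge\E\psi(X')$ for all continuous convex $\psi$. In particular the relation is closed.

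If $N$ is a $\pi$-reversible stochastic matrix, the channel $NW$ has posterior $XN$. The product $W\otimes W'$ returns two conditionally independent outputs. Both operations are continuous and preserve $\succeq$. Define
\[
\iota(W)=\E\|X-\pi\|_1,\qquad G(W)=\E[X^\top X],\qquad
w(W)=\frac{\E|\det(X_1,\dots,X_\varphi)|}{\varphi!\prod_x\pi_x},
\]
where the $X_j$ are independent copies of $X$. We call $w$ the \emph{volume}.
\begin{lemma}[Volume]\label{lem:vol}
The volume is continuous, increasing for $\succeq$, and at most $w(I)=1$. It is positive if and only if $G(W)$ is invertible, and $w(NW)=|\det N|\,w(W)$. If the output space is finite, then $w(W)$ is the sum of the absolute values of the $\varphi\times\varphi$ minors of $W$, and $\|zW\|_1\ge w(W)\|z\|_\infty$ for all row vectors $z$.
\end{lemma}

Let $S_\eta=(1-\eta)I+\eta\Pi$. It commutes with every $M_t$.
\begin{definition}[Solvability]
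Let $J\subset[0,\infty)$ be a compact interval and $0\le\eta\le1/10$. Let $\T=\T(Q,J,\eta)$ be the smallest set of channels containing $I$ and closed under
\begin{equation}\label{eq:rec}
(W_1,W_2)\mapsto S_\eta M_{t_1}W_1\otimes S_\eta M_{t_2}W_2,\qquad t_1,t_2\in J.
\end{equation}
We call $(Q,J,\eta)$ \emph{solvable} if $\inf_{\T}\iota>0$.
\end{definition}
Thus $\T$ consists of the root-to-leaves channels of finite binary trees with extra noise $\eta$ on each edge. Its closure $\overline\T$ is also closed under~\eqref{eq:rec}.
\begin{proposition}[Solvable Triples]\label{prop:solv}
\leavevmode
\begin{enumerate}
\item If $g<\grec(Q)$, then $(Q,[0,g],0)$ is solvable.
\item If $0<f\le g<\gst(Q)$, then $(Q,[f,g],\eta)$ is solvable for some $\eta>0$.
\item If $g<g^*$, or if $Q$ is equal-input or group-based and $g<\grec(Q)$, then $(Q,[0,g],\eta)$ is solvable for some $\eta>0$.
\end{enumerate}
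\end{proposition}

\subsection{Full Rank}

Consider a partition of $\Phi$ such that $Q$ preserves the space of functions that are constant on its blocks. Replacing each state by its block gives another GTR model on the same tree. We call its (unnormalized) rate matrix a \emph{lumping} of $Q$. The partition into singletons is allowed.
\begin{proposition}[Full Rank after Lumping]\label{prop:rank}
If $(Q,J,\eta)$ is solvable, then $Q$ has a lumping $\bar Q$ with at least two states such that $w$ is bounded away from $0$ on $\T(\bar Q,J,\eta)$.
\end{proposition}

\subsection{Stability and Compression}

\begin{lemma}[Absorbing Small Errors]\label{lem:absorb}
If $W_j\to W$, $w(W)>0$ and $\eta>0$, then $W_j\succeq S_\eta W$ for all large $j$.
\end{lemma}
Let $\W$ be the set of channels $W$ such that $W\succeq U$ for some $U\in\overline\T$.
\begin{proposition}[Stability]\label{prop:stab}
Suppose $\eta>0$ and $\inf_\T w>0$. There are $\delta,w_0>0$ such that, whenever $W_1,W_2$ are within distance $\delta$ of $\W$ and $t_1,t_2\in J$,
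\[
w(W_i)\ge w_0\qquad\text{and}\qquad M_{t_1}W_1\otimes M_{t_2}W_2\in\W.
\]
\end{proposition}
The next lemma compresses a channel without knowing it. The criterion is that of the information bottleneck~\cite{TPB99}. We write $\MI$ for mutual information.
\begin{lemma}[Compression]\label{lem:comp}
For all $\delta,w_1>0$ there are a finite set $\Sigma$, with $|\Sigma|\ge\varphi$, and $\eps_1>0$ with the following property. Let $W,W'$ be channels into $\Sigma^2$ and assume:
\begin{itemize}
\item $\mathrm{[Full\ Rank]}$ $w(W')\ge w_1$;
\item $\mathrm{[Accuracy]}$ $\hP$ is a law for a pair $(s,s')$ with $\|\hP-W^\top\diag(\pi)W'\|_1\le\eps_1$.
\end{itemize}
If $K:\Sigma^2\to\Sigma$ maximizes $\MI(K(s);s')$ under $\hP$, then $d(W,WK)\le\delta/2$.
\end{lemma}

\section{Reconstructing General Trees}\label{sec:trees}

Fix a solvable triple $(Q,J,\eta)$ with $[f,g]\subseteq J\subseteq[0,g]$. By Proposition~\ref{prop:rank} we may pass to a lumping, so we assume $\inf_\T w>0$. Let $\gamma=-\mathrm{tr}\,Q$, so that $\det M_t=e^{-\gamma t}$. Implicit constants in this section and its proofs depend only on $(Q,J,\eta)$. From now on $\xi_v$ denotes the whole sequence at $v$.

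\subsection{Candidates}

A \emph{candidate} is a rooted binary tree whose leaves are distinct elements of $[n]$. It is either a leaf or a pair $Z=(A,B)$ of candidates with $\min A<\min B$. We write $|Z|$ for its number of leaves and $C\sqsubseteq Z$ if $C$ is the subtree below some node of $Z$. The \emph{span} $[Z]$ is the smallest subtree of $T$ containing the leaves of $Z$. The \emph{clade} $Z_u$ is the subtree of the true rooted phylogeny below $u$.

\begin{definition}[Valid Candidates]
A leaf $a$ is \emph{valid}, and we set $P_a=P_a^\circ=\Reg(a)=\{a\}$. Valid candidates $A,B$ \emph{face each other at $u,v$} if their spans are vertex-disjoint and the path joining the spans has endpoints $u\in P_A^\circ$ and $v\in P_B^\circ$. In that case $Z=(A,B)$ is \emph{valid}. The joining path is its \emph{bridge} $P_Z$, and $P_Z^\circ$ is the set of interior vertices of $P_Z$. The \emph{region} $\Reg(Z)$ is the set of leaves of $T$ whose nearest vertex on $P_Z$ is $u$ or $v$.
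\end{definition}
If $C$ is a proper subtree of a valid candidate, we write $r(C)$ for the vertex where the bridge of its parent meets $[C]$.

\begin{definition}[Signature]
The \emph{tag} of $(A_1,A_2)$ is $(\min A_1,\min A_2)$, and the tag of a leaf $a$ is $(a,a)$. The \emph{signature} of $Z=(A,B)$ consists of $|Z|$ and the tags of $A$ and $B$. The signature of a leaf $a$ is $(1,a,a,a,a)$.
\end{definition}
There are at most $n^5$ signatures. The signature of $(A,B)$ is a function of those of $A$ and $B$.

\begin{lemma}[Geometry of Valid Candidates]\label{lem:geom}
Let $Z$ be valid.
\begin{enumerate}
\item The sets $P_C^\circ$, $C\sqsubseteq Z$, partition the vertices of $[Z]$. If $C\ne Z$, the rest of $[Z]$ is attached to $[C]$ at $r(C)$ only. Subtrees $C,D\sqsubseteq Z$ with no common leaf face each other at $r(C),r(D)$.
\item The bridge and region of $Z$ depend only on its signature. Whether and where two valid candidates face each other depends only on their signatures.
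\item If $Z=(A,B)$, every leaf in $\Reg(A)$ has $r(A)$ as its nearest vertex on $P_Z$, and similarly for $B$. In particular $\Reg(A)\cup\Reg(B)\subseteq\Reg(Z)$.
\item Every clade is valid and is the only valid candidate with its signature. If $|Z|=n$, then $Z$ with its root suppressed is $T$.
\end{enumerate}
\end{lemma}

\subsection{Algorithm}

Each stored candidate $Z$ carries a message $m_Z\in\Omega^k$, where $\Omega=\Sigma^2$ for a finite set $\Sigma$. We regard $\Phi$ as a subset of $\Omega$. A \emph{message rule} computes $m_{(A,B)}$, and possibly auxiliary sequences, from the data stored with $A$, $B$ and their subtrees. It must be deterministic and commute with permutations of the sites. Section~\ref{sec:rules} gives two rules, each with its own $\Sigma$ and constant $w_0\in(0,1]$. Set $\beta=\frac14w_0^2e^{-4\gamma g}$.

Let $\hP^{AB}$ be the empirical joint law of $m_A$ and $m_B$ over the $k$ sites. The \emph{similarity} of $A$ and $B$ is
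\[
\om(A,B)=\frac1{\prod_x\pi_x}\sum_{\substack{\Omega_1,\Omega_2\subseteq\Omega\\|\Omega_1|=|\Omega_2|=\varphi}}\big|\det\hP^{AB}_{\Omega_1,\Omega_2}\big|.
\]
This is a rectangular version of the determinant behind the log-det distance~\cite{Ste94}; see~\cite{ACH11} for a related quantity. The algorithm is given in Figure~\ref{fig:algo}. Its table has at most $n^5$ entries, so it runs in polynomial time.

\begin{figure}[ht]
\framebox{\begin{minipage}{0.96\textwidth}\small
\textbf{Algorithm}\\
\textit{Input:} Sequences $(\xi_a)_{a\in[n]}$;\\
\textit{Output:} Tree;
\begin{itemize}
\item Create a table indexed by signatures. Store each leaf $a$ with $m_a=\xi_a$.
\item For $\ell=2,\dots,n$, go through all $Z=(A,B)$ with $A,B$ stored and $|A|+|B|=\ell$, in lexicographic order of the signatures of $A$ and $B$. Perform the following tests.
\begin{enumerate}
\item \textbf{Disjointness.} $A$ and $B$ have no common leaf.
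\item \textbf{Proximity.} $\om(C,D)\ge2\beta$ whenever $C$ is $A$ or a child of $A$, and $D$ is $B$ or a child of $B$.
\item \textbf{Four-Point Test.} For every proper subtree $C$ of $Z$, all $C_1,C_2\sqsubseteq C$, and all $D_1,D_2\sqsubseteq Z$ having no leaf in $C$,
\[
|\om(C_1,D_1)\om(C_2,D_2)-\om(C_1,D_2)\om(C_2,D_1)|\le\gamma f\beta^9.
\]
\end{enumerate}
If $Z$ passes and the entry for its signature is empty, apply the message rule and store $Z$ there.
\item Output a stored candidate with $n$ leaves, with its root suppressed.
\end{itemize}
\end{minipage}}
\caption{Algorithm.}\label{fig:algo}
\end{figure}

\subsection{The Ideal Run}

For the analysis, define the \emph{ideal run} by adding a fourth test: $A$ and $B$ must face each other. This run stores only valid candidates. Call a signature \emph{valid} if some valid candidate has it. Let $m_\sg$ be the message that the ideal run stores at $\sg$, or a fixed constant sequence if that entry stays empty.

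\begin{lemma}[Locality]\label{lem:local}
For every valid signature $\sg$, the message $m_\sg$ is a function of the sequences at the leaves in $\Reg(\sg)$. This function commutes with permutations of the sites.
\end{lemma}

Let $\hW_{\sg,u}$ be the empirical channel from $\xi_u$ to $m_\sg$. That is, $\hW_{\sg,u}(x,a)$ is the fraction of the sites with $\xi^i_u=x$ at which $m^i_\sg=a$. (If there is no such site, the row is a fixed distribution.) We write $\hW_{A,u}$ if $A$ is stored at $\sg$.

Let $\ev$ be the following event. For all valid signatures $\sg,\sg'$ that face each other, say at $u,v$, and all vertices $z$ on the path from $u$ to $v$, the empirical law of $(\xi_z,m_\sg,m_{\sg'})$ is within $\eps$ in $\ell_1$ of
\[
(x,a,b)\mapsto\pi_x\,\big(M_{\tau(z,u)}\hW_{\sg,u}\big)(x,a)\,\big(M_{\tau(z,v)}\hW_{\sg',v}\big)(x,b).
\]
\begin{proposition}[Concentration]\label{prop:conc}
For any message rule, $\prob[\ev^c]\le O(n^{11})e^{-\Omega(\eps^2k)}$. On $\ev$, if $A,B$ are stored in the ideal run and face each other at $u,v$, then
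\begin{equation}\label{eq:sim}
\om(A,B)=w(\hW_{A,u})\,e^{-\gamma\tau(u,v)}\,w(\hW_{B,v})+O(\eps).
\end{equation}
\end{proposition}
We take $\eps=\eps_0f$, where $\eps_0>0$ is a sufficiently small constant.
\begin{proposition}[Accuracy of the Tests]\label{prop:tests}
Assume $\ev$ holds, and let $A,B$ be stored in the ideal run. If they face each other, then $(A,B)$ passes the disjointness and four-point tests. Otherwise it fails at least one of the three tests. Consequently the algorithm coincides with the ideal run on $\ev$.
\end{proposition}
This holds for any message rule. The choice of rule matters only for the true clades.

\subsection{Putting it All Together}\label{sec:rules}

\paragraph{Rule for arbitrary lengths.}
Assume $\eta>0$. Take $\delta,w_0$ from Proposition~\ref{prop:stab}, and take $\Sigma$ from Lemma~\ref{lem:comp} with $w_1=e^{-2\gamma g}w_0$. Among all maps $\Omega\to\Sigma$, let $K_A$ maximize the empirical mutual information between $K_A(m_A)$ and $m_B$, with ties broken in a fixed order. Define $K_B$ symmetrically, and set
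\[
m_{(A,B)}=\big(K_A(m_A),K_B(m_B)\big).
\]

\paragraph{Rule for discretized lengths.}
Assume $\eta=0$ and $f=\Delta$. Let $w_*=\inf_\T w$ and $w_0=\frac14e^{-\gamma g}w_*$. Partition the simplex into finitely many cells, indexed by $\Sigma$, and let $K$ map a point to its cell. Choose the cells so small that replacing the output of any channel by the cell of its posterior lowers the volume by at most $w_*/2$. This is possible because $w$ is uniformly continuous.

With $Z=(A,B)$ we store sequences $\hX_A,\hX_B$ of points of the simplex, and we set $m_Z=(K(\hX_A),K(\hX_B))$. If $A$ is a leaf, $\hX^i_A$ is the point mass at its state. If $A=(A_1,A_2)$ and $A_1=(A_{11},A_{12})$, let $t_1$ be the multiple of $\Delta$ in $[\Delta,g]$ nearest to
\begin{equation}\label{eq:length}
\frac1{2\gamma}\ln\frac{\om(A_{11},A_{12})\,\om(A_2,B)}{\om(A_{11},A_2)\,\om(A_{12},B)},
\end{equation}
or $\Delta$ if this is undefined. If $A_1$ is a leaf, use the same formula with $A_{11}=A_{12}=A_1$ and $\om(A_{11},A_{12})$ replaced by $1$. Define $t_2$ symmetrically. Using the sequences stored with $A$, set
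\[
\hX_A^i(x)\propto\big(\hX^i_{A_1}M_{t_1}\big)(x)\,\big(\hX^i_{A_2}M_{t_2}\big)(x)\big/\pi_x.
\]
Define $\hX_B$ in the same way.

\begin{proposition}[Clades are Stored]\label{prop:clades}
Use the first rule on $\Y^{f,g}$ or the second on $\Y^{\Delta,g}_\Delta$. With probability $1-O(n^{11})e^{-\Omega(\eps^2k)}$, the ideal run stores every clade.
\end{proposition}

\section{From Distances to Sequences}\label{sec:suff}

We return to the original state space. For a leaf $a$ and a state $j$, let $x_{a,j}\in\{0,1\}^k$ be the indicator of the sites where $a$ has state $j$. Fix a state $j_0$, write $x_a=x_{a,j_0}$, and let $\bX$ be the $n\times k$ matrix with rows $x_a^\top$. The correlation matrices give us the vectors
\[
\bX x_{b,j}=\big(k\widehat F^{ab}_{j_0j}\big)_{a\in[n]}.
\]
\begin{lemma}[Spanning]\label{lem:span}
Under the assumptions of Theorem~\ref{thm:suff}, with probability at least $1-e^{-p^2n/8}$ the matrices $x_ax_a^\top$, $a\in[n]$, span the symmetric $k\times k$ matrices.
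\end{lemma}
This property is a form of Schur independence, under which Kueng and Tropp~\cite{KT19} recover a binary matrix from its Gram matrix by semidefinite programming. For completeness we give a direct argument. Let $\circ$ denote the entrywise product.
\begin{lemma}[Products]\label{lem:prod}
If the spanning property holds, then $\bX$ is injective, and $\bX(y\circ z)$ can be computed in polynomial time from $\bX y$, $\bX z$ and the correlation matrices.
\end{lemma}

\appendix
\section{Proofs}\label{sec:proofs}

\begin{appproof}{Lemma~\ref{lem:vol}}
The function $|\det|$ is continuous, and convex in each argument. This gives continuity and monotonicity, hence $w(W)\le w(I)=1$. Both $w(W)>0$ and the invertibility of $G(W)$ say that the support of $X$ spans $\mathbb R^\Phi$. The formula for $NW$ holds because its posterior is $XN$.

For finite outputs, the identity $W(x,s)=\prob[s]X_x(s)/\pi_x$ gives the expression in terms of minors. For any matrix with $\varphi$ rows, the sum of the absolute $\varphi\times\varphi$ minors is at most the product of the $\ell_1$-norms of the rows. Apply this to $W$ with row $x$ replaced by $zW$. This replacement multiplies every minor by $z_x$, so $|z_x|w(W)\le\|zW\|_1$.
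\end{appproof}

\begin{appproof}{Theorem~\ref{thm:thresholds} and Proposition~\ref{prop:solv}}
\emph{Monotonicity.} We have $S_\eta W\preceq W$, since $S_\eta W$ replaces the output by an independent copy with probability $\eta$. Hence increasing the noise on any edge degrades the channel of a tree and lowers $\iota$. Since
\[
e^{tQ_\eps}=S_{1-e^{-\eps t}}M_t,
\]
the map $\eps\mapsto\grec(Q_\eps)$ is nonincreasing. So $\gst$ exists and is at most $\grec$.

Part 1 of the proposition is the definition of $\grec$, with zero lengths included by continuity. For part 2, choose $\eps>0$ with $g<\grec(Q_\eps)$ and take $\eta\le1-e^{-\eps f}$. Conversely, if $(Q,[0,g],\eta)$ is solvable with $\eta>0$, then $g\le\gst(Q)$, because $1-e^{-\eps g}\le\eta$ for small $\eps$.

\emph{Kesten-Stigum zone.} This is the usual second-moment argument; see~\cite{MP03}. For $h\in L^2(\pi)$, let $R_h(W)$ be the least value of $\E\hat h^2$ over functions $\hat h$ of the output with $\E[\hat h\mid\xi]=h(\xi)$. It is $+\infty$ if there is no such function. Let $W=N_1W_1\otimes N_2W_2$. Using the estimator of one child, or the average of both, gives
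\begin{equation}\label{eq:moment}
R_h(W)\le\min_iR_{N_i^{-1}h}(W_i),\qquad
R_h(W)\le\frac14\sum_{i=1,2}R_{N_i^{-1}h}(W_i)+\frac12\|h\|^2.
\end{equation}
Let $\nu$ be a unit eigenvector of $Q$ with eigenvalue $-1$, and let $\theta=(1-\eta)e^{-g}$. If $g<g^*$, then $2\theta^2>1$ for some $\eta>0$. On $\T(Q,[0,g],\eta)$ we get
\[
R_\nu(W)\le\frac{\max_iR_\nu(W_i)}{2\theta^2}+\frac12,
\]
so $R_\nu$ is bounded. An unbiased estimator satisfies $1=\E[\hat h\cdot(X-\pi)\nu]$. Cauchy-Schwarz then gives $1\le2\|\nu\|_\infty^2R_\nu(W)\iota(W)$. So the triple is solvable, and $g^*\le\gst$.

\emph{Equal-input and group-based models.} For each $s>0$ we can write $M_s=S_\eta N$, where $\eta>0$ and $N$ is a convex combination of permutation matrices commuting with $Q$. In the equal-input case $N=I$. In the group-based case $M_s$ is convolution with a positive measure, and the permutations are translations.

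Let $H_\ell$ be the channel of the complete tree of depth $\ell$ with all lengths $g'$. Such a permutation of the input of $M_tH_\ell$ can be simulated by applying it to all the leaves. So $NM_tH_\ell\preceq M_tH_\ell$. For $t\le g<g'$, and $\eta$ corresponding to $s=g'-g$, it follows that
\[
M_{g'}H_\ell\preceq S_\eta M_gH_\ell\preceq S_\eta M_tH_\ell.
\]
We may decrease $\eta$ so that $\eta\le1/10$. By induction, a channel in $\T(Q,[0,g],\eta)$ coming from a tree of height at most $\ell$ dominates $H_\ell$. Hence $\inf_\ell\iota(H_\ell)>0$ implies that $(Q,[0,g],\eta)$ is solvable.

Let $g_0$ be the supremum of the $g'$ with $\inf_\ell\iota(H_\ell)>0$. We have shown $g_0\le\gst$, and $\grec\le g_0$ by definition. So the three thresholds agree, and part 3 of the proposition follows.

\emph{Almost every matrix.} The value $\gst(Q_\eps)$ is the right limit at $\eps$ of the monotone function $\eps\mapsto\grec(Q_\eps)$. The two therefore agree outside a countable set. For fixed $\pi$, rate matrices are parametrized by symmetric positive arrays $r$ through $Q_{xy}=r_{xy}\pi_y$ for $x\ne y$, and $Q_\eps$ corresponds to $r+\eps$. Both thresholds are Borel, since $\inf_\T\iota$ is an infimum of continuous functions of $(Q,g)$. By Fubini's theorem they agree almost everywhere. The exceptional set is invariant under scaling of $Q$, so normalization plays no role.
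\end{appproof}

\begin{appproof}{Proposition~\ref{prop:rank}}
We use induction on $\varphi$. Let $R(W)=\sup_{\|h\|=1}R_h(W)$. Unbiasedness is the linear constraint $\E[\hat hX_x]=\pi_xh(x)$ for all $x$. By least squares, $1/R(W)$ is the smallest eigenvalue of $\diag(\pi)^{-1/2}G(W)\diag(\pi)^{-1/2}$, so it is continuous in $W$. If $R$ is bounded on $\T$, then $w>0$ on the compact set $\overline\T$, and we take $\bar Q=Q$.

Assume now that $R$ is unbounded. Let $\theta_t$ be the smallest eigenvalue of $S_\eta M_t$, and let $\theta=\min_{t\in J}\theta_t>0$. For $W$ as in~\eqref{eq:rec}, the bounds~\eqref{eq:moment} give
\begin{equation}\label{eq:R}
R(W)\le\theta^{-2}\min_iR(W_i),\qquad
R(W)\le\tfrac23\max_iR(W_i)+\tfrac12\quad\text{if }\theta_{t_1}^2,\theta_{t_2}^2\ge\tfrac34.
\end{equation}
The last condition holds for small $t_1,t_2$, because $\eta\le1/10$.

\emph{A limiting tree.} By~\eqref{eq:R}, $R$ is finite on $\T$. Choose trees $T_j$ whose values $R_j$ tend to infinity. After replacing $T_j$ by a subtree, we may assume that no subtree has a larger value. A leaf at depth $\ell$ forces $R_j\le\theta^{-2\ell}$, so $T_j$ is eventually complete to any given depth. Pass to a subsequence along which the length of each edge, and the channel at each vertex $u$ of the infinite binary tree, converge. The limits $W_u\in\overline\T$ satisfy~\eqref{eq:rec}, and $G$ is singular at the root.

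Every vertex $u$ has an edge of positive limiting length somewhere below it. Otherwise, for every $\ell$ and all large $j$, the value of $R$ at $u$ in $T_j$ would be at most $(2/3)^\ell R_j+3/2$. But this value is at least $\theta^{2\,\mathrm{depth}(u)}R_j$, which is a contradiction for large $\ell$.

\emph{An invariant algebra.} Let $V_u$ be the space of functions $x\mapsto\E[\psi(s)\mid\xi=x]$, where $s$ is the output of $W_u$ and $\psi$ is bounded. It contains the constants, so it is preserved by $S_\eta$. Its dimension is the rank of $G(W_u)$, which is at least $2$ by solvability. If $u$ has children $u_1,u_2$, then
\[
V_u=\mathrm{span}\{h_1h_2:\ h_i\in M_{t_i}V_{u_i}\}\supseteq M_{t_1}V_{u_1}+M_{t_2}V_{u_2}.
\]
Choose $v$ with $\dim V_v$ minimal. Then $2\le\dim V_v<\varphi$, and the dimension is constant below $v$. For $u$ below $v$ we get $V_u=M_{t_1}V_{u_1}=M_{t_2}V_{u_2}$, so $V_u$ is closed under products. It is therefore the space of functions constant on the blocks of a partition of $\Phi$.

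Follow a path below $v$ that contains infinitely many edges of positive length. There are finitely many partitions, so some $V=V_u$ on this path satisfies $M_tV=V$ with $t>0$. Since $Q$ is a polynomial in $M_t$, the space $V$ is $Q$-invariant. It defines a lumping $Q'$ with at least $2$ and fewer than $\varphi$ states.

\emph{The lumping is solvable.} Take any finite tree with lengths in $J$ and noise $\eta$, and observe each leaf through $W_u$. The resulting channel lies in $\overline\T$, so its $\iota$ is at least $\inf_\T\iota$. The output of $W_u$ depends on its input only through the block. So this channel is dominated by the one revealing the blocks at the leaves. The latter depends only on the block at the root, and it has the same $\iota$ as the channel of the tree under $Q'$. Thus $(Q',J,\eta)$ is solvable, and the induction hypothesis applies. (For $\varphi=2$ the argument shows that $R$ is bounded.)
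\end{appproof}

\begin{appproof}{Lemma~\ref{lem:absorb}}
Let $\mu_j,\mu$ be the laws of the posteriors $X_j,X$, and fix $\zeta>0$. Partition the simplex into finitely many cells of diameter at most $\zeta$ with $\mu$-null boundaries. The $\mu_j$-mass of each cell converges to its $\mu$-mass. Couple the cells of $X_j$ and $X$ maximally, and sample the two points independently given their cells. For large $j$, the vector
\[
D(X)=X-\E[X_j\mid X]
\]
then satisfies $\|D(X)\|_1\le2\zeta$ almost surely. It has mean zero, and its coordinates sum to zero.

The matrices $G_j=G(W_j)$ converge to an invertible matrix. So, if $\zeta$ is small enough, then for all large $j$ the function
\[
q_X(z)=1+\frac{1-\eta}{\eta}\,D(X)G_j^{-1}z^\top
\]
is nonnegative on the simplex. We have $\int z\,q_X(z)\,d\mu_j(z)=\pi+\frac{1-\eta}{\eta}D(X)$. Summing coordinates shows that $q_X\mu_j$ is a probability measure. Also $\E\,q_X(z)=1$ for every $z$.

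Let $Y$ equal $X_j$ with probability $1-\eta$, and otherwise draw $Y$ from $q_X\mu_j$. Then $Y\sim\mu_j$ and
\[
\E[Y\mid X]=(1-\eta)X+\eta\pi=XS_\eta.
\]
Jensen's inequality and Blackwell's theorem give $W_j\succeq S_\eta W$.
\end{appproof}

\begin{appproof}{Proposition~\ref{prop:stab}}
The set $\W$ is compact, and $w\ge\inf_\T w>0$ on it. We claim that, for some $\delta>0$, every channel within $\delta$ of $\W$ dominates $S_\eta U$ for some $U\in\overline\T$. If not, a sequence of counterexamples converges to some $W\in\W$, with $W\succeq U\in\overline\T$. By Lemma~\ref{lem:absorb} they eventually dominate $S_\eta W\succeq S_\eta U$, a contradiction.

So $W_i\succeq S_\eta U_i$ with $U_i\in\overline\T$. This gives $w(W_i)\ge w_0:=(1-\eta)^{\varphi-1}\inf_\T w$, and
\[
M_{t_1}W_1\otimes M_{t_2}W_2\succeq S_\eta M_{t_1}U_1\otimes S_\eta M_{t_2}U_2\in\overline\T.
\]
\end{appproof}

\begin{appproof}{Lemma~\ref{lem:comp}}
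Let $\zeta=w_1^2\delta^2/(24\varphi^2)$. Let $s,s'$ be the outputs of $W\otimes W'$, and let $X$ be the posterior given $s$. For a map $K$, put $X^K=\E[X\mid K(s)]$ and
\[
\mathrm{loss}(K)=\MI(s;s')-\MI(K(s);s')=\MI(s;s'\mid K(s)).
\]
Entropy $H$ is uniformly continuous on the simplex. So there is a finite partition of the simplex into convex cells on each of which $H$ varies by at most $\zeta$. Index the cells by $\Sigma$, enlarged if necessary, and let $K_0(s)$ be the cell of $X$. Then
\[
\mathrm{loss}(K_0)\le\MI(s;\xi\mid K_0(s))=\E\big[H(X^{K_0})-H(X)\big]\le\zeta.
\]
Choose $\eps_1$ so that moving a law on $\Sigma\times\Sigma^2$ by $\eps_1$ changes its mutual information by at most $\zeta$. The empirical maximizer $K$ then has $\mathrm{loss}(K)\le3\zeta$. By Pinsker's inequality and Lemma~\ref{lem:vol},
\[
\mathrm{loss}(K)=\E\,\mathrm{KL}\big(XW'\,\big\|\,X^KW'\big)\ge\frac12\E\|(X-X^K)W'\|_1^2\ge\frac{w_1^2}{2\varphi^2}\big(\E\|X-X^K\|_1\big)^2.
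\]
Hence $d(W,WK)\le\E\|X-X^K\|_1\le\delta/2$.
\end{appproof}

\begin{appproof}{Lemma~\ref{lem:geom}}
If $Z=(A,B)$, the vertex set of $[Z]$ is the disjoint union of $[A]$, $[B]$ and $P_Z^\circ$. The bridge is attached to $[A]$ at a vertex of $P_A^\circ$, which lies in the span of neither child of $A$. Part 1 follows by induction. The same induction shows that $Z$ is obtained from $[Z]$ by placing a root on $P_Z$ and suppressing the other vertices of degree $2$.

If $A$ has tag $(a_1,a_2)$, the path from $a_1$ to $a_2$ contains $P_A$ and lies in $[A]$. So $P_Z$ is the path joining the paths given by the two tags, and it is determined by the signature.

Now let $A,B$ be valid. Suppose that $P_A,P_B$ are disjoint and are joined by a path from $u\in P_A^\circ$ to $v\in P_B^\circ$. If $A$ is not a leaf, this path leaves $u$ by its only edge outside $P_A$. Both $[A]$ and $\Reg(A)$ lie in the union of $u$ and the other two branches at $u$. The same holds for $B$, so $A$ and $B$ face each other at $u,v$. The converse is immediate. This proves parts 2 and 3.

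Clades are valid by induction, and $\Reg(Z_u)$ is the leaf set of $Z_u$. A valid candidate with the same signature has the same bridge and the same size, and its leaves lie in this region. It therefore has the same leaf set, and so equals $Z_u$. The last claim holds because $[Z]=T$ when $|Z|=n$.
\end{appproof}

\begin{appproof}{Lemma~\ref{lem:local}}
We prove the claim by induction on size for the whole entry at $\sg$: the candidate, if there is one, with the data of all its subtrees. Consider the pairs $(\sg_1,\sg_2)$ of valid signatures that face each other and combine to give $\sg$. By Lemma~\ref{lem:geom}, this list does not depend on the sequences, and $\Reg(\sg_1)\cup\Reg(\sg_2)\subseteq\Reg(\sg)$.

The entry at $\sg$ comes from the first pair in the list whose entries are nonempty and pass the tests. The tests and the message rule use only those two entries. The tests are invariant under permutations of the sites, and the rule commutes with them.
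\end{appproof}

\begin{appproof}{Proposition~\ref{prop:conc}}
Let $m,\xi,y$ be random sequences of length $k$ over finite alphabets. Assume that $m$ and $y$ are conditionally independent given $\xi$, and that the law of $(m,\xi)$ is invariant under permutations of the sites. Condition on $\xi$, on $y$, and on the empirical law of $(m,\xi)$. The entries of $m$ at the sites with $\xi^i=x$ are then in uniformly random order.

So the number of sites with $(m^i,\xi^i,y^i)=(a,x,b)$ is hypergeometric, with at most $k$ draws. Hoeffding's inequality holds for sampling without replacement~\cite{Hoe63}. Writing $\hP$ for empirical laws, it gives
\begin{equation}\label{eq:hoeff}
\prob\Big[\big|\hP(a,x,b)-\hP(a\mid x)\hP(x,b)\big|>t\Big]\le2e^{-2t^2k}.
\end{equation}

Fix $\sg,\sg',u,v,z$ as in the definition of $\ev$. By Lemmas~\ref{lem:geom} and~\ref{lem:local}, $m_\sg$ is a function of the leaves behind $u$, and $m_{\sg'}$ is a function of the leaves behind $v$. Both functions commute with permutations. By the Markov property, \eqref{eq:hoeff} applies with
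\[
(m,\xi,y)=\big(m_\sg,\ \xi_u,\ (\xi_z,\xi_v,m_{\sg'})\big)
\qquad\text{and}\qquad
(m,\xi,y)=\big(m_{\sg'},\ \xi_v,\ (\xi_u,\xi_z)\big).
\]
Apply also the ordinary Hoeffding inequality to the i.i.d.\ triples $(\xi^i_u,\xi^i_z,\xi^i_v)$. Together these give the required approximation, except with probability $O(1)e^{-\Omega(\eps^2k)}$. There are $O(n^{11})$ choices of $(\sg,\sg',z)$.

On $\ev$, summing over $\xi_z$ and using reversibility gives
\begin{equation}\label{eq:pair}
\big\|\hP^{AB}-\hW_{A,u}^\top\,\diag(\pi)\,M_{\tau(u,v)}\hW_{B,v}\big\|_1\le\eps.
\end{equation}
Each $\varphi\times\varphi$ minor of this matrix product is a product of four determinants. Summing absolute values gives~\eqref{eq:sim}.
\end{appproof}

\begin{appproof}{Proposition~\ref{prop:tests}}
For a proper subtree $C$ of a valid candidate, write $w_C=w(\hW_{C,r(C)})$.

Suppose that $A$ and $B$ face each other. Then they have no common leaf, and $Z$ is valid. In the four-point test, $C_i$ and $D_j$ face each other, and the path from $r(C_i)$ to $r(D_j)$ passes through $r(C)$. By~\eqref{eq:sim},
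\[
\om(C_i,D_j)=\big(w_{C_i}e^{-\gamma\tau(r(C_i),r(C))}\big)\big(w_{D_j}e^{-\gamma\tau(r(C),r(D_j))}\big)+O(\eps).
\]
The tested quantity is thus $O(\eps)$, and the test is passed if $\eps_0$ is small.

Now suppose that $A$ and $B$ do not face each other, but pass the first two tests. Let $L=\gamma^{-1}\ln(1/\beta)$. By~\eqref{eq:sim}, two stored candidates that face each other and have similarity at least $2\beta$ are joined by a path of length at most $L$, and have volume at least $\beta$ at its ends. In particular, all bridges of subtrees of $A$ and $B$ have length at most $L$, and $w_C\ge\beta$ for all their proper subtrees $C$.

We will find a proper subtree $C=(C_1,C_2)$ of $Z$, and subtrees $D_1,D_2$ with no leaf in $C$, such that:
\begin{itemize}
\item each $C_i$ faces each $D_j$, at vertices $c_i,d_j$ where the volumes are at least $\beta$;
\item the path from $c_1$ to $c_2$ and the path from $d_1$ to $d_2$ have total length $L'\le5L$, and they intersect in a segment of length $\ell\ge f$.
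\end{itemize}
The sums $\tau(c_1,d_1)+\tau(c_2,d_2)$ and $\tau(c_1,d_2)+\tau(c_2,d_1)$ are then $L'$ and $L'-2\ell$ in some order. By~\eqref{eq:sim}, the tested quantity is at least
\[
\beta^4e^{-5\gamma L}\big(e^{2\gamma f}-1\big)-O(\eps)\ge2\gamma f\beta^9-O(\eps),
\]
so the four-point test fails.

\emph{Case 1: the spans intersect.} Choose $C\sqsubseteq A$ and $D\sqsubseteq B$ with intersecting spans and $|C|+|D|$ minimal. Neither is a leaf, since $A$ and $B$ have no common leaf. Let $C_i,D_j$ be their children. By minimality, $[C_i]$ misses $[D]$ and $[D_j]$ misses $[C]$. So $P_C$ and $P_D$ share a vertex interior to both. As degrees in $T$ are at most $3$, they share an edge. The path from $c_i=r(C_i)$ to $d_j=r(D_j)$ runs inside $P_C\cup P_D$, so $C_i$ and $D_j$ face each other at these vertices. Here $L'\le2L$.

\emph{Case 2: the spans are disjoint.} Let the joining path run from $u\in[A]$ to $v\in[B]$. By symmetry assume $u\notin P_A^\circ$, so that $A$ is not a leaf. Take a child of $A$ whose span misses $u$. Take a child of $B$ whose span misses $v$, or $B$ itself if it is a leaf. These two face each other, and the path joining them passes through $u$ and $v$. The proximity test therefore gives $\tau(u,v)\le L$.

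We have $u\in P_C^\circ$ for a proper subtree $C$ of $A$. The vertex $u$ has an edge outside $[A]$. Hence $C$ is not a leaf and $u\ne r(C)$. Let $C_1,C_2$ be the children of $C$ and let $D_1$ be its sibling, with $c_i=r(C_i)$ and $d_1=r(D_1)$.

If $B$ is a leaf, let $D_2=B$ and $d_2=v$; its volume is $1$, since on $\ev$ every state occurs at $v$. Otherwise $v\in P_D^\circ$ for some $D\sqsubseteq B$ that is not a leaf. Let $D_2$ be a child of $D$ and $d_2=r(D_2)$.

Each $C_i$ faces each $D_j$ at $c_i,d_j$. The path from $d_1$ to $d_2$ passes through $r(C)$, $u$ and $v$ in this order, so its length is at most $4L$. It meets $P_C$ in the segment from $r(C)$ to $u$, which has length at least $f$. This is the required configuration.

The last claim follows by induction on the steps of the algorithm.
\end{appproof}

\begin{appproof}{Proposition~\ref{prop:clades}}
Work on $\ev$. For a stored clade $Z_v$ with $v\ne\rho$, write $W_v=\hW_{Z_v,v}$. We show by induction from the leaves that every clade is stored, and that $w(W_v)\ge w_0$ for $v\ne\rho$. At a leaf, $W_v=I$.

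Let $u$ have children $u_1,u_2$, at distances $t_1,t_2$, and let $A=Z_{u_1}$ and $B=Z_{u_2}$. The pairs in the proximity test face each other at distance at most $4g$. By~\eqref{eq:sim} and the induction hypothesis, their similarities are at least $4\beta-O(\eps)\ge2\beta$. The other tests are passed by Proposition~\ref{prop:tests}. No other valid candidate has the signature of $Z_u$, so $Z_u$ is stored. It remains to bound $w(W_u)$ when $u\ne\rho$.

\emph{First rule.} We add to the induction the statement that $W_v$ is within $\delta/2$ of $\W$. It holds at the leaves, and it implies $w(W_v)\ge w_0$ by Proposition~\ref{prop:stab}.

By~\eqref{eq:pair}, Lemma~\ref{lem:comp} applies with $W=W_{u_1}$ and $W'=M_{t_1+t_2}W_{u_2}$, whose volume is at least $w_1$. So $W_{u_1}K_A$ is within $\delta$ of $\W$. Symmetrically, so is $W_{u_2}K_B$. By Proposition~\ref{prop:stab},
\[
W^*=M_{t_1}W_{u_1}K_A\otimes M_{t_2}W_{u_2}K_B\in\W.
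\]
By the definition of $\ev$ with $z=u$, the entries of $W_u$ are within $O(\eps)$ of those of $W^*$. On a fixed finite output space, a channel depends uniformly continuously on its entries. So $d(W_u,W^*)\le\delta/2$ if $\eps_0$ is small.

\emph{Second rule.} Let $m^*_u$ be the message that $Z_u$ would receive if the true branch lengths were used in place of~\eqref{eq:length} throughout. Its sites are i.i.d., and each records the cells of the exact posteriors at $u_1$ and $u_2$. Its channel from $\xi_u$ therefore has volume at least $e^{-\gamma g}w_*/2=2w_0$. By Hoeffding's inequality, except with probability $O(n)e^{-\Omega(\eps^2k)}$, the empirical channel from $\xi_u$ to $m^*_u$ has volume at least $w_0$ for all $u\ne\rho$.

On this event, we add to the induction the statement that all lengths used so far for clades are exact. The four pairs in~\eqref{eq:length} are pairs of clades that face each other at distance at most $4g$, with volumes at least $w_0$. The volumes cancel when we substitute~\eqref{eq:sim}. So~\eqref{eq:length} equals the length of the edge above the root of $A_1$, up to $O(\eps)$. The same holds when $A_1$ is a leaf, since its volume is $1$. As $\eps=\eps_0\Delta$, rounding gives the exact length. Hence $m_{Z_u}=m_u^*$ and $w(W_u)\ge w_0$.
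\end{appproof}

\begin{appproof}{Lemma~\ref{lem:span}}
Condition on the states at all internal vertices. The entries of $\bX$ are then independent. Each takes both values $0$ and $1$ with probability at least $p$, because all entries of $M_t=M_{t-f}M_f$ are at least $p$ for $t\ge f$.

Reveal the rows one at a time. While the span is incomplete, some nonzero symmetric matrix $S$ is orthogonal to it. On $\{0,1\}^k$, the form $x^\top Sx$ is a nonzero multilinear polynomial of degree at most $2$. Take a monomial of maximal degree and fix all other variables. The polynomial remains nonzero as a function of the one or two remaining variables. So it is nonzero at the next row with probability at least $p^2$, and in that case the dimension increases.

The failure probability is thus at most
\[
\prob\big[\mathrm{Bin}(n,p^2)<k(k+1)/2\big]\le e^{-p^2n/8},
\]
by Chernoff's bound, since $k(k+1)/2\le k^2\le p^2n/2$.
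\end{appproof}

\begin{appproof}{Lemma~\ref{lem:prod}}
If $\bX y=0$, then $yy^\top$ is orthogonal to every $x_ax_a^\top$, so $y=0$. Next, solve the linear system
\[
\tfrac12\big[(\bX y)(\bX z)^\top+(\bX z)(\bX y)^\top\big]=\sum_a\alpha_a(\bX x_a)(\bX x_a)^\top
\]
for $\alpha$. Its coefficients are known, and it has a solution by the spanning property. Since $\bX$ is injective, any solution satisfies $\frac12(yz^\top+zy^\top)=\sum_a\alpha_ax_ax_a^\top$. Comparing diagonals gives $y\circ z=\sum_a\alpha_ax_a$. Hence $\bX(y\circ z)=\sum_a\alpha_a\bX x_a$.
\end{appproof}

\begin{appproof}{Theorem~\ref{thm:suff}}
Assume the spanning property. We maintain a partition of the sites, representing a class with indicator $y$ by $\bX y$. Start with a single class, represented by $\sum_j\bX x_{b,j}$ for any leaf $b$.

For each leaf $b$ in turn, use Lemma~\ref{lem:prod} to replace each class $y$ by the nonempty classes among $y\circ x_{b,j}$, $j\in\Phi$, and record $j$ for each. Empty classes are recognized because $\bX$ is injective. There are never more than $k$ classes, and the representing vectors have integer entries at most $k$.

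At the end, the sites in a class have the same state at every leaf, and these states have been recorded. The columns of $\bX$ are distinct, so each class is a single site.
\end{appproof}

\begin{appproof}{Theorem~\ref{thm:main}}
\emph{Parts 1 and 2.} Take the solvable triple provided by Proposition~\ref{prop:solv}. In part 1 we may assume $f=\Delta$. Let $k=\lceil\kappa f^{-2}\log n\rceil$, with $\kappa$ large in terms of the triple. When $J=[0,g]$, this constant depends only on $Q$ and $g$.

By Propositions~\ref{prop:conc}, \ref{prop:tests} and~\ref{prop:clades}, with probability $1-O(1/n)$ the algorithm stores only valid candidates, and it stores $Z_\rho$. By Lemma~\ref{lem:geom} it outputs $T$. Its output does not depend on the order of the sites. For large $n$ we have $k\le p\sqrt{n/2}$, so Theorem~\ref{thm:suff} lets us run it from the correlation matrices alone.

\emph{Part 3.} We follow the strategy of~\cite{MRS11}, with a contraction argument in the manner of~\cite{JM04}. For a channel $U$ whose columns $u_s=U(\cdot,s)$ are positive, let
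\[
\disc(U)=\sum_l\pi_l\sum_s\frac{\var_\pi(u_s)}{u_s(l)}.
\]
Below, $c$ denotes constants depending only on $Q$ and $g$.

First, $\var_\pi(M_gu)\le e^{-2g}\var_\pi(u)$. By convexity, $\sum_l\pi_l/(M_gu)(l)\le\sum_l\pi_l/u(l)$. Hence $\disc(M_gU)\le e^{-2g}\disc(U)$.

Second, put
\[
d^l_{xy}=\sum_s\frac{u_s(x)u_s(y)}{u_s(l)}-1=\sum_s\frac{(u_s(x)-u_s(l))(u_s(y)-u_s(l))}{u_s(l)}.
\]
Then $|d^l_{xy}|\le c\,\disc(U)$ and
\[
\disc(U)=\frac12\sum_{l,x,y}\pi_l\pi_x\pi_y\big(d^l_{xx}-2d^l_{xy}+d^l_{yy}\big).
\]
Passing from $U$ to $U\otimes U$ squares each $1+d^l_{xy}$. So $\disc(U\otimes U)\le2\disc(U)+c\,\disc(U)^2$.

Third, the entries of $M_g$ are positive. For any channel $W$ with finite output, this gives $\disc(M_gW)\le c\,\E\|X-\pi\|_1^2\le2c\,\iota(W)$.

Now let $g>\grec(Q)\ge g^*$, and fix $\lambda$ with $2e^{-2g}<\lambda<1$. There is a phylogeny $T_0$ with lengths at most $g$ whose channel $W_0$ has arbitrarily small $\iota$. By continuity we may take its lengths to be positive multiples of $\Delta=g/N$ for some integer $N$. Let
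\[
U_0=M_gW_0,\qquad U_{\ell+1}=M_g(U_\ell\otimes U_\ell).
\]
If $\iota(W_0)$ is small enough, the three bounds give $\disc(U_\ell)\le\lambda^\ell$. By Cauchy-Schwarz, the rows of $U_\ell$ are within $c\lambda^{\ell/2}$ of each other in total variation.

Take four labeled copies of the tree defining $U_\ell$, each including its top edge. Join them in two pairs, and join the two pairs to a root by edges of length $g$. Two different pairings give two phylogenies in $\Y^{\Delta,g}_\Delta$ with different topologies and $n=2^{\ell+2}|T_0|$ leaves.

Under both, the law of one site is within $4c\lambda^{\ell/2}$ of the same product of four rows of $U_\ell$. Take $0<\alpha<\frac12\log_2(1/\lambda)$ and $k\le n^\alpha$. The total variation distance between the two laws of the data then tends to $0$. Every method therefore fails on one of the two phylogenies with probability at least $1/2-o(1)$.
\end{appproof}

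\end{document}
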